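\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\NN{{\mathbb N}} \def\ZZ{{\mathbb Z}} \def\RR{{\mathbb R}} \def\TT{{\mathbb T}}
\def\cA{{\mathcal A}} \def\cE{{\mathcal E}} \def\cG{{\mathcal G}}
\def\cU{{\mathcal U}} \def\cV{{\mathcal V}} \def\cX{{\mathcal X}}
\def\bx{{\mathbf x}} \def\by{{\mathbf y}}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Periodicity of Lyapunov optimizing measures for $C^k$ and analytic expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k\in\{2,3,\dots,\infty\}$, the maps in an open and dense set of $C^k$ expanding circle maps have exactly one Lyapunov minimizing measure and exactly one Lyapunov maximizing measure, and both are periodic. Such maps are also dense among the analytic ones. In a generic family with $q$ parameters, the exceptional parameters have Hausdorff dimension at most $q-1$, and this bound is sharp.

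This settles the conjecture of Jenkinson and Morris, which was known for $k=2$.
\end{abstract}

\section{Introduction}
\subsection{Main theorems}

Ergodic optimization asks which invariant measures give the extreme averages of a function. For a hyperbolic system and a typical regular function, these measures are expected to be periodic. Hunt and Ott \cite{HO} formulated this for Lebesgue typical parameters in a family of functions, and Yuan and Hunt \cite{YH} for topologically generic functions. Over expanding maps, the topological version was proved for Lipschitz functions by Contreras \cite{C}, and for $C^1$ functions by Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}. This paper concerns the variant, introduced in \cite{CLT}, where the function is the logarithm of the derivative, so that only the map can be perturbed.

Write $\TT=\RR/\ZZ$. A $C^1$ map $T:\TT\to\TT$ is \emph{expanding} if $|(T^n)'|\ge c\lambda^n$ for all $n$, with constants $c>0$ and $\lambda>1$. The spaces of expanding maps of class $C^k$ and $C^{k,\chi}$, with their usual topologies, are denoted by $\cE^k$ and $\cE^{k,\chi}$. A $T$-invariant probability measure is \emph{Lyapunov minimizing} (\emph{maximizing}) if it minimizes (maximizes)
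$$\mu\longmapsto\int\log|T'|\,d\mu$$
among all such measures. It is \emph{periodic} if it is the uniform measure $\delta_\Gamma$ on a periodic orbit $\Gamma$.

Consider the maps which have a unique Lyapunov minimizing measure and a unique Lyapunov maximizing measure, both periodic. Let $\cU$ be the interior of this set of maps in $\cE^2$.

\begin{theoremalph}\label{Thm:A}
For every $k\in\{2,3,\dots,\infty\}$, the set $\cU\cap\cE^k$ is open and dense in $\cE^k$.
\end{theoremalph}

We obtain it from an analytic version.

\begin{theoremalph}\label{Thm:B}
Let $T$ be a real analytic expanding map and let $\rho,\epsilon>0$. There is a real trigonometric polynomial $v$ such that $|v|<\epsilon$ on the strip $\{|{\rm Im}\,z|\le\rho\}$ and $T+v\in\cU$.
\end{theoremalph}

The proof also measures the complement of $\cU$. A \emph{$C^k$ family with $q$ parameters} is a $C^k$ map $(s,x)\mapsto T_s(x)$ on $[0,1]^q\times\TT$. The families of expanding maps form a Baire space in the $C^k$ topology.

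\begin{theoremalph}\label{Thm:C}
Let $k\in\{2,3,\dots,\infty\}$ and $q\ge1$. For a generic $C^k$ family of expanding maps with $q$ parameters, the compact set $\{s:T_s\notin\cU\}$ has Hausdorff dimension at most $q-1$. For a nonempty open set of families, it is nonempty and has dimension at least $q-1$.
\end{theoremalph}

Thus, along a generic curve of maps, periodic optimization fails only on a set of dimension zero. Theorem~\ref{Thm:A} proves all cases of \cite[Conjecture 1]{JM}.

\begin{conj}[Jenkinson--Morris]
Whenever $k\ge2$ is an integer, the maps whose Lyapunov minimizing measure is unique and periodic form a residual subset of $\cE^k$.
\end{conj}

Huang, Xu and Yang \cite{HXY} proved the case $k=2$ and treated the spaces $\cE^{1,\chi}$, after earlier work of Contreras, Lopes and Thieullen \cite{CLT} in H\"older topologies. Their perturbations are bumps near a periodic orbit, which need not be small in $C^3$, and they left $k>2$ open. The case $k=1$ is false, since the generic minimizing measure then has full support \cite{JM}. For $k>2$, the best previous result known to us is that of Gao and Shen \cite{GS}: generically, Lyapunov optimizing measures have zero entropy.

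The closest work is by Gao, Shen and Zhang \cite{GSZ}. They fix an analytic (or a generic) expanding circle map and prove that a typical $C^k$ function has a periodic optimizing measure. There, as in the joint genericity theorems of \cite{HHJL}, the function is perturbed freely. In the Lyapunov problem it is not. After conjugating to a fixed map, it depends nonlinearly on $T$ and is in general only H\"older continuous.

We follow the general scheme of \cite{GSZ}: zero entropy, then transversality of backward orbits in the spirit of Tsujii \cite{Ts}, and finally a linear identity forced by non-periodicity. Such identities go back to Bousch \cite{Bou} and to the study of flowers \cite{Br,HJ}. Our contribution is to express the identity by a functional with three properties.
\begin{itemize}
\item It is continuous on every H\"older space, so it survives the conjugacy.
\item It is carried by a Lebesgue null set, which lets us break the identity by perturbing the map.
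\item Up to countably many choices, it is determined by finitely many points of a set of dimension zero. This gives the bound $q-1$.
\end{itemize}

\subsection{Discussions on general functions and higher dimensions}

The method also applies when $T$ is fixed and the function varies. Consider the functions $f$ for which exactly one $T$-invariant measure minimizes $\int f\,d\mu$, and this measure is periodic. Let $\cV(T)$ be the interior of this set in $C^1(\TT)$.

\begin{theoremalph}\label{Thm:D}
Let $T\in\cE^{1,\chi}$ with $\chi\in(0,1]$, and let $k\in\{2,3,\dots,\infty\}$. Then $\cV(T)\cap C^k(\TT)$ is open and dense in $C^k(\TT)$, and it is prevalent if $k<\infty$. For a generic $C^k$ family of functions $f_s$ with $q\ge1$ parameters, the set $\{s:f_s\notin\cV(T)\}$ has Hausdorff dimension at most $q-1$.
\end{theoremalph}

Here a Borel set is \emph{prevalent} if some compactly supported probability measure gives full measure to all its translates. Theorems A and B of \cite{GSZ} require $T$ to be analytic or generic, and give exceptional sets of Lebesgue measure zero. The $C^k$ Yuan--Hunt conjecture for \emph{every} $T\in\cE^k$, $k\ge2$, is recorded there as open; Theorem~\ref{Thm:D} proves it. For Lipschitz functions on subshifts of finite type, prevalence was recently established by Hao, Koval and Li \cite{HKL}.

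The proof of Proposition~\ref{Pro:relation} below uses that the phase space has dimension one. We make no claim about the higher-dimensional conjectures of \cite{HXY}. Nor do we treat the Lyapunov problem in $\cE^{k,\chi}$ for $k\ge2$, where analytic maps are not dense.

\section{Proofs of Theorems~\ref{Thm:A}--\ref{Thm:D}}

Fix a degree $D$, put $b=|D|\ge2$, and let $E(x)=Dx$. For $0<a<1$, the H\"older space $C^{0,a}(\TT)$ has seminorm $[\,\cdot\,]_a$ and norm $\|\cdot\|_a$. The letter $C$ stands for constants that may change from line to line. For a continuous function $\phi$, let $\alpha(\phi)$ be the minimum of $\int\phi\,d\mu$ over $E$-invariant probability measures.

We start from Ma\~n\'e's Lemma in its calibrated form; see \cite{Bou,CLT,C}.

\begin{lem}\label{Lem:Mane}
For every $\phi\in C^{0,a}(\TT)$ there is a continuous function $u$, called a \emph{calibrated sub-action}, such that
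$$u(x)+\alpha(\phi)=\min_{Ey=x}\big(u(y)+\phi(y)\big)\qquad\text{for all }x\in\TT.$$
\end{lem}

Given such a function $u$, set
$$Z=\{y:u(y)+\phi(y)=u(Ey)+\alpha(\phi)\},\qquad K=K(\phi,u)=\bigcap_{n\ge0}E^{-n}Z.$$
These sets are compact, $E(Z)=\TT$, and $Z\cap E^{-1}K=K$. In particular $E(K)=K$. An invariant measure minimizes $\phi$ if and only if it is supported in $K$.

A \emph{past} of $x_0$ is a sequence $\bx=(x_n)_{n\ge0}$ with $Ex_{n+1}=x_n$. The space $\widehat\TT$ of all pasts is compact for the metric $\sup_nb^{-n}d(x_n,y_n)$. A past is \emph{calibrated} if $x_n\in Z$ for all $n\ge1$. For $\xi\in\RR$, let $\bx+\xi$ be the past $(x_n+D^{-n}\xi)_{n\geq 0}$. If $\bx$ is calibrated, then iterating Lemma~\ref{Lem:Mane} along $\bx$ and $\bx+\xi$ gives
\begin{equation}\label{f.support}
u(x_0+\xi)-u(x_0)\le S(\bx,\xi):=\sum_{n\ge1}\big(\phi(x_n+D^{-n}\xi)-\phi(x_n)\big).
\end{equation}
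Every point has a calibrated past, so $[u]_a\le[\phi]_a/(b^a-1)$.

Call $\phi$ \emph{locked} if $K(\phi,u)$ is a single periodic orbit for every calibrated sub-action $u$. Then $\phi$ has a unique minimizing measure $\delta_\Gamma$, and $K(\phi,u)=\Gamma$ for all $u$. This property is stable, by an argument from \cite{CLT,GSZ}.

\begin{lem}\label{Lem:open}
If $\phi$ is locked, $\phi_n\to\phi$ uniformly and $\sup_n[\phi_n]_a<\infty$, then $\phi_n$ is locked for all large $n$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the minimizing orbit of $\phi$. Suppose that $K(\phi_n,u_n)\ne\Gamma$ along a subsequence, and normalize $u_n(0)=0$. By the H\"older bound, a further subsequence of $u_n$ converges uniformly to a calibrated sub-action $u$ of $\phi$. All accumulation points of the sets $K(\phi_n,u_n)$ lie in $K(\phi,u)=\Gamma$. Near $\Gamma$ we have $d(Ex,\Gamma)=b\,d(x,\Gamma)$, so a nonempty invariant set close to $\Gamma$ equals $\Gamma$. This is a contradiction.
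\end{proof}

We identify an expanding map $T$ of degree $D$ with a lift to $\RR$, chosen continuously when $T$ varies. By Shub \cite{Sh}, there is an increasing homeomorphism $h_T$ with
$$h_T(x+1)=h_T(x)+1,\qquad T\circ h_T=h_T\circ E.$$
By expansion, it is the only continuous solution of these equations.

\begin{lem}\label{Lem:conjugacy}
\begin{enumerate}
\item The map $h_T$ depends continuously on $T\in\cE^1$ in the uniform norm. It is H\"older, with locally uniform exponent and constant.
\item The functions $h_T-{\rm id}$, $T'\circ h_T$ and $T''\circ h_T$, as elements of $C^0(\TT)$, are $C^2$ functions of $T\in\cE^5$. The derivative of $h_T$ in the direction $v$ is $Y_v\circ h_T$, where
$$Y_v=-\sum_{n\ge0}\frac{v\circ T^n}{(T^{n+1})'}.$$
\item For $T\in\cE^2$ one has $\|Y_v\|_{1/2}\le C\|v\|_\infty^{1/2}\|v\|_{C^1}^{1/2}$, where $C$ depends only on $T$.
\end{enumerate}
\end{lem}
\begin{proof}
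If $|(T^n)'|\ge2$, the conjugacy equations for $T$ and a nearby map $\widetilde T$ give
$$2\|h_T-h_{\widetilde T}\|_\infty\le\|h_T-h_{\widetilde T}\|_\infty+\|T^n-\widetilde T^n\|_\infty.$$
If $|x-y|\le b^{-n}$, then $|T^nh_T(x)-T^nh_T(y)|\le1$, so $|h_T(x)-h_T(y)|\le c^{-1}\lambda^{-n}$. This proves the first item.

The composition $(g,\xi)\mapsto g\circ({\rm id}+\xi)$ is a $C^2$ map from $C^3(\TT)\times C^0(\TT)$ to $C^0(\TT)$. Apply the implicit function theorem to
$$T\circ({\rm id}+\xi)-E-\xi\circ E=0.$$
At $\xi=h_T-{\rm id}$, the derivative in $\xi$ is $\dot\xi\mapsto(T'\circ h_T)\dot\xi-\dot\xi\circ E$. It is inverted by a Neumann series because $T$ is expanding. Differentiating the equation gives $v+T'Y_v=Y_v\circ T$, and the second item follows.

The $n$-th term of $Y_v$ is bounded by $C\lambda^{-n}\|v\|_\infty$. Its derivative is bounded by $C\|v\|_{C^1}$, because
$$\frac{(T^m)''}{((T^m)')^2}=\sum_{i<m}\Big(\frac{T''}{T'\cdot(T^{m-i})'}\Big)\circ T^i$$
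is bounded uniformly in $m$. Since $[g]_{1/2}\le(2\|g\|_\infty\|g'\|_\infty)^{1/2}$, summing over $n$ proves the third item.
\end{proof}

The following is the Main Theorem of \cite{GS}.

\begin{thm}[Gao--Shen]\label{Thm:GS}
Let $T$ be a real analytic expanding circle map and $f$ a real analytic function. Either $f=g\circ T-g+{\rm const}$ for a real analytic $g$, or every invariant measure minimizing or maximizing $\int f\,d\mu$ has zero entropy.
\end{thm}

We use zero entropy through the next lemma.

\begin{lem}\label{Lem:small}
For each $\eta>0$ there is a countable family $\cX_\eta$ of compact subsets of $\TT$, each of upper box dimension less than $\eta$, with the following property. Every compact set $K$ with $E(K)\subset K$ and zero topological entropy lies in a member of $\cX_\eta$. In particular, such a set $K$ has box dimension zero.
\end{lem}
\begin{proof}
Call $[ib^{-n},(i+1)b^{-n}]$ an arc of level $n$. For a nonempty collection $\cA$ of arcs of level $n$, let $X(\cA)$ be the set of points whose $E^n$-orbit stays in $\bigcup\cA$. An arc of level $nl$ contains $b^n$ arcs of level $n(l+1)$, and $E^{nl}$ sends them onto distinct arcs of level $n$. So at most $3\#\cA$ of them meet $X(\cA)$. Hence $X(\cA)$ has upper box dimension at most $\log(3\#\cA)/(n\log b)$. Let $\cX_\eta$ consist of the sets $X(\cA)$ for which this number is less than $\eta$.

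Two points at distance at least $b^{-n}$ are $(n,1/(2b))$-separated. So if $K$ has zero entropy, it meets $e^{o(n)}$ arcs of level $n$. Take these arcs as $\cA$, with $n$ large.
\end{proof}

\subsection{Linear relations forced by the failure of locking}

In this subsection $T\in\cE^1$, $f\in C^1(\TT)$, $h=h_T$ and $\phi=f\circ h$. We introduce two kinds of quantities that are linear in $f$.

\paragraph{Slopes of pasts.} Define a continuous function on $\widehat\TT$ by
\begin{equation}\label{f.slope}
P(\bx)=\sum_{n\ge1}\frac{f'(hx_n)}{(T^n)'(hx_n)}=\sum_{n\ge1}\frac{f'(hx_n)}{T'(hx_1)\cdots T'(hx_n)}.
\end{equation}
The point $h(x_n+D^{-n}\xi)$ is the image of $h(x_0+\xi)$ under an inverse branch of $T^n$. So $S(\bx,\xi)$ is a $C^1$ function of the variable $h(x_0+\xi)$, with derivative $P(\bx+\xi)$. Therefore
\begin{equation}\label{f.mean-value}
S(\bx,\xi)=\big(h(x_0+\xi)-h(x_0)\big)P(\bx+\xi')\quad\text{for some }|\xi'|\le|\xi|.
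\end{equation}

\paragraph{Functionals attached to arcs.} We describe a closed arc, possibly a point, by an interval of length at most $1$ in $[0,2]$ that projects onto it. A \emph{configuration of size $M$} is a list $\theta=(J_i,A_i,B_i)_{i=1}^M$ of closed arcs such that $|J_i|\le1/b$ and the arcs $E(J_i)$ have disjoint interiors. Listing the endpoints identifies the set $\Theta_M$ of configurations with a compact subset of $[0,2]^{6M}$.

Put $W=\bigcup_iJ_i$, and let $y_i$ be the left endpoint of $J_i$. For an arc $A$, define
$$A^{(0)}=A,\qquad A^{(n+1)}=W\cap E^{-1}A^{(n)}.$$
Cut $A^{(n)}$ at the $2M$ endpoints of the arcs $E(J_i)$. Each open piece has at most one lift to $W$. By induction, and up to a finite set,
\begin{equation}\label{f.arcs}
A^{(n)}\text{ is a union of at most $1+2Mn$ arcs, of total length at most }b^{-n}.
\end{equation}

Suppose that $X$ is, up to a finite set, a finite union of arcs $[c_l,d_l]$ with disjoint interiors. We write $\Delta_X\psi=\sum_l(\psi(d_l)-\psi(c_l))$. This does not depend on the decomposition, and it is additive in $X$. Let $\sigma=D/b\in\{\pm1\}$. For $\zeta\in\ZZ^M$ and a H\"older function $\psi$, set
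\begin{align*}
U(A,\psi)&=\sum_{n\ge1}\sigma^n\Delta_{A^{(n)}}\psi,\\
z_{\zeta,\theta}(\psi)&=\sum_{i=1}^M\zeta_i\big(\psi(y_i)+U(A_i,\psi)-U(B_i,\psi)\big).
\end{align*}

\begin{lem}\label{Lem:functional}
For all $M$, $\zeta$ and $a\in(0,1)$ there is $C$ such that, for $\theta,\tilde\theta\in\Theta_M$,
$$|z_{\zeta,\theta}(\psi)|\le C\|\psi\|_a,\qquad|z_{\zeta,\theta}(\psi)-z_{\zeta,\tilde\theta}(\psi)|\le C\|\psi\|_a\,|\theta-\tilde\theta|^{a/2}.$$
\end{lem}
\begin{proof}
The convergence of the series and the first bound follow from \eqref{f.arcs}. Let $\delta=|\theta-\tilde\theta|$, and let $A$, $\tilde A$ be corresponding arcs of the two configurations. We have $A^{(n)}=E^{-n}A\cap\bigcap_{l<n}E^{-l}W$, and $E$ preserves Lebesgue measure. So the symmetric difference of $A^{(n)}$ and $\tilde A^{(n)}$ has measure at most $(2Mn+2)\delta$. By \eqref{f.arcs}, the sets $A^{(n)}\setminus\tilde A^{(n)}$ and $\tilde A^{(n)}\setminus A^{(n)}$ consist of at most $Cn$ arcs, each of length at most $\min\{Cn\delta,b^{-n}\}$. Thus
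$$|\Delta_{A^{(n)}}\psi-\Delta_{\tilde A^{(n)}}\psi|\le Cn\,[\psi]_a\,(n\delta)^{a/2}b^{-na/2}.$$
Sum over $n\ge1$, and use $|\psi(y_i)-\psi(\tilde y_i)|\le[\psi]_a\delta^a$.
\end{proof}

\begin{pro}\label{Pro:relation}
Let $u$ be a calibrated sub-action of $\phi=f\circ h$. Suppose that $K=K(\phi,u)$ has zero topological entropy and is not a single periodic orbit. Then at least one of the following holds.
\begin{enumerate}
\item[\rm(a)] There are distinct periodic orbits $\Gamma,\Gamma'$ of $E$ with $\int\phi\,d\delta_\Gamma=\int\phi\,d\delta_{\Gamma'}$.
\item[\rm(b)] There are pasts $\bx,\by$ with all entries in $K$ such that $x_0=y_0$, $x_1\ne y_1$ and $P(\bx)=P(\by)$.
\item[\rm(c)] There are $M$, $\zeta\in\ZZ^M$ and $\theta\in\Theta_M$ such that every endpoint in $\theta$ is rational or lies in $K$, and $z=z_{\zeta,\theta}$ satisfies $z(\phi)=0$. Moreover, $z(\psi)=0$ for every H\"older $\psi$ vanishing near $K$, and $z(g\circ h)\ne0$ for some $g\in C^\infty(\TT)$.
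\end{enumerate}
\end{pro}

\begin{proof}
We assume that (a) and (b) fail, and prove (c).

\paragraph{The optimal inverse branch.} We first describe $Z$ near $K$.

\begin{Claim}
Each $x\in K$ has a punctured neighborhood in which every point has exactly one preimage in $Z$.
\end{Claim}
\begin{proof}[Proof of the Claim]
Otherwise there are nonzero $\xi_j\to0$, all of the same sign, such that $x+\xi_j$ has calibrated pasts $\bx^j,\by^j$ with $x_1^j\ne y_1^j$. We may assume that they converge to calibrated pasts $\bx,\by$ of $x$. Their entries lie in $K$ because $Z\cap E^{-1}K=K$. Also $x_1\ne y_1$, since $d(x_1^j,y_1^j)\ge1/b$. By \eqref{f.support},
$$-S(\bx^j,-\xi_j)\le u(x+\xi_j)-u(x)\le S(\by,\xi_j).$$
Divide by $|h(x+\xi_j)-h(x)|$ and use \eqref{f.mean-value}. In the limit, $\pm P(\bx)\le\pm P(\by)$, where $\pm$ is the sign of $\xi_j$. Exchanging the two sequences of pasts gives the opposite inequality. So (b) holds, contrary to our assumption.
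\end{proof}

By compactness there are an open set $O\supset K$ and a finite set $\Sigma\subset K$ such that $\Sigma$ is exactly the set of points of $O$ with more than one preimage in $Z$. For $x\in O\setminus\Sigma$, let $\tau(x)$ be the preimage in $Z$. Since $Z$ is closed, $\tau$ is continuous. Hence it is locally an inverse branch of $E$.

Since $K$ has zero entropy, $K\ne\TT$. Choose $\epsilon>0$ such that the closed $\epsilon$-neighborhood of $K$ is contained in $O$ and is not the whole circle. Let $V$ be a finite union of disjoint closed arcs with rational endpoints, which contains the closed $\epsilon/2$-neighborhood of $K$ and lies in the $\epsilon$-neighborhood. Let $N$ be the number of these arcs.

Take $x\in V\setminus K$ and a nearest point $x'\in K$. On the half-open arc from $x$ to $x'$, the map $\tau$ is a single inverse branch. Its limit at $x'$ lies in $Z\cap E^{-1}K=K$. Thus
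\begin{equation}\label{f.contract}
d(\tau x,K)\le d(x,K)/b\qquad\text{for }x\in V\setminus K.
\end{equation}
It follows that $W:=Z\cap E^{-1}V$ is contained in $V$.

The set $\Sigma$ is not empty. Otherwise $\tau:V\to V$ contracts each component by the factor $1/b$, and $K=\tau^n(K)\subset\tau^n(V)$ for every $n$. Then $K$ has at most $N$ points. Since $E(K)=K$, it is a union of periodic orbits. There are at least two of them, which gives (a).

\paragraph{Counting the arcs.} The boundary of $W$ lies in $Z\cap E^{-1}(\partial V\cup\Sigma)$. So $W$ has finitely many components $J_1,\dots,J_M$. They are closed arcs, possibly points, and each endpoint is rational or lies in $K$. Since $V\ne\TT$, the map $E$ is injective on each $J_i$. The arcs $E(J_i)$ cover $V$, and two of them can meet only in $\Sigma$. Each component of $V$ contains $E(J_i)$ for at least one index $i$. A component that meets $\Sigma$ does so for at least two. Therefore $M\ge N+1$.

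Consider the linear system
\begin{equation}\label{f.cycle}
\sum_{i=1}^M\zeta_i=0,\qquad\sum_{i:\,J_i\subset V'}\zeta_i=\sum_{i:\,E(J_i)\subset V'}\zeta_i\quad\text{for each component $V'$ of $V$}.
\end{equation}
The sum of the last $N$ equations is trivial, so the rank is at most $N<M$. Fix a nonzero solution $\zeta\in\ZZ^M$.

For $x\in V$, let $o(x)$ be the left endpoint of the component of $V$ containing $x$. With $y_i$ the left endpoint of $J_i$, take the subarcs
$$A_i=[o(y_i),y_i],\qquad B_i=[o(Ey_i),Ey_i]$$
of $V$. This defines $\theta\in\Theta_M$, with endpoints as required in (c). Let $z=z_{\zeta,\theta}$.

\paragraph{Coboundaries on $W$.}
\begin{Claim}
Let $\psi$ be H\"older. Suppose that $\psi=w\circ E-w+c$ on $W$, where $w$ is a H\"older function on $V$ and $c$ is a constant. Then $z(\psi)=0$.
\end{Claim}
\begin{proof}[Proof of the Claim]
Let $A\subset V$ be an arc. Every $A^{(n)}$ lies in $V=E(W)$. So $E$ maps $A^{(n+1)}$ onto $A^{(n)}$, bijectively up to finite sets. Hence
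$$\Delta_{A^{(n)}}w=\sigma\Delta_{A^{(n+1)}}(w\circ E)=\sigma\Delta_{A^{(n+1)}}\psi+\sigma\Delta_{A^{(n+1)}}w.$$
By \eqref{f.arcs}, $\Delta_{A^{(n)}}w\to0$. Iterating, we get $\Delta_Aw=U(A,\psi)$. Applying this to $A_i$ and $B_i$ gives
$$z(\psi)=\sum_i\zeta_i\big(c-w(o(y_i))+w(o(Ey_i))\big),$$
which vanishes by \eqref{f.cycle}.
\end{proof}

Since $W\subset Z$, the Claim with $w=u$ gives $z(\phi)=0$.

Next, let $\psi$ be H\"older and vanish near $K$. The map $\tau$ sends $V\setminus K$ into itself. Put $w=0$ on $K$ and $w=\sum_{n\ge1}\psi\circ\tau^n$ on $V\setminus K$. By \eqref{f.contract}, only finitely many terms are not identically zero, and all terms vanish on a common neighborhood of $K$. So $w$ is locally H\"older on the compact set $V$, and hence H\"older. It satisfies $\psi=w\circ E-w$ on $W$, and therefore $z(\psi)=0$.

Finally, the compact sets $h(J_i)$ are disjoint. Choose a smooth $g$ equal to $\zeta_i$ on $h(J_i)$. For $n\ge1$ we have $A^{(n)}\subset W$, so $U(A,g\circ h)=0$ for every arc $A$. Thus $z(g\circ h)=\sum_i\zeta_i^2>0$.
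\end{proof}

\subsection{The perturbation results}

Let $e_1=1$, $e_{2l}=\cos2\pi lx$ and $e_{2l+1}=\sin2\pi lx$ for $l\ge1$. Give $\Omega=[-1,1]^\NN$ the product topology and the product of the normalized Lebesgue measures. For positive weights $\varepsilon_j$ and $t\in\Omega$, put
$$v_t=\sum_{j\ge1}t_j\varepsilon_je_j.$$

\begin{thm}\label{Thm:perturb-map}
Let $(T_s)$ be a $C^\infty$ family of real analytic expanding maps with $q\ge1$ parameters. Take $\varepsilon_j=\varepsilon e^{-j^2}$, with $\varepsilon>0$ so small that all maps $T_s+v_t$ are expanding. Then for almost every $t$,
$$\dim_H\{s:T_s+v_t\notin\cU\}\le q-1.$$
\end{thm}

\begin{thm}\label{Thm:perturb-function}
Let $T\in\cE^{1,\chi}$, and let $(f_s)$ be a $C^2$ family of functions with $q\ge1$ parameters. Take $\varepsilon_j=\varepsilon j^{-R}$, with $\varepsilon>0$ and $R\ge4$. Then for almost every $t$,
$$\dim_H\{s:f_s+v_t\notin\cV(T)\}\le q-1.$$
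\end{thm}

We first deduce the main theorems.

\begin{proof}[Proof of Theorems~\ref{Thm:A} and \ref{Thm:B}]
Let $T$ be analytic. Apply Theorem~\ref{Thm:perturb-map} to the constant family $T_s=T$, with $q=1$. The exceptional set is either empty or $[0,1]$, so $T+v_t\in\cU$ for almost every $t$. Since $\cU$ is open, we may replace $v_t$ by a long partial sum. For small $\varepsilon$, all partial sums are as small as we wish on the given strip. This proves Theorem~\ref{Thm:B}. Theorem~\ref{Thm:A} follows from the Cauchy estimates and the density of analytic maps in $\cE^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Let $\cG_n$ be the set of families for which $\{s:T_s\notin\cU\}$ can be covered by finitely many open balls whose radii satisfy $\sum r_i^{q-1+1/n}<1/n$. The complement of these balls in $[0,1]^q$ is compact and $\cU$ is open, so $\cG_n$ is open. Every family can be approximated by one for which $T_s(x)-Dx$ is a polynomial in $s$, $\cos2\pi x$ and $\sin2\pi x$. So $\cG_n$ is dense by Theorem~\ref{Thm:perturb-map}. The upper bound holds on the residual set $\bigcap_n\cG_n$.

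For the lower bound, consider
$$T_s(x)=2x+\frac{2s_1-1}{10}\sin2\pi x.$$
The compact set of $E$-invariant measures minimizing $\log|T'|\circ h_T$ is upper semicontinuous in $T$. For $T=T_s$ it equals $\{\delta_0\}$ when $s_1=0$, and it does not contain $\delta_0$ when $s_1=1$. Now take any nearby family, and a segment crossing the cube in the $s_1$-direction. The sets of minimizers at its two ends are disjoint. If all maps on the segment were in $\cU$, the minimizer would vary continuously in the countable set of periodic measures, and would thus be constant. So the exceptional set meets every such segment. It projects onto $[0,1]^{q-1}$, and its dimension is at least $q-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:D}]
For $k<\infty$, take $R=k+2$. The law of $v_t$ then has compact support in $C^k(\TT)$, and $\|v_t\|_{C^k}\le C\varepsilon$. Theorem~\ref{Thm:perturb-function} for constant families gives prevalence and density. The statement on families follows by means of the sets $\cG_n$, as above. For $k=\infty$, apply these arguments with an arbitrarily large finite exponent, and then replace $v_t$ by a partial sum. This is allowed because $\cV(T)$ and $\cG_n$ are open in the $C^2$ topology.
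\end{proof}

\subsection{The proof of Theorem~\ref{Thm:perturb-map}}\label{Sec:map}

Let $\Lambda=[0,1]^q\times\Omega$. For $p=(s,t)\in\Lambda$, write
$$T_p=T_s+v_t,\qquad h_p=h_{T_p},\qquad f_p=\log|T_p'|,\qquad\phi_p=f_p\circ h_p.$$
Let $P_p$ be the function \eqref{f.slope} for the pair $(T_p,f_p)$. The relations in Proposition~\ref{Pro:relation} are zeros of the following countably many functions:
\begin{equation}\label{f.tests}
\begin{array}{lll}
{\rm(a)}&\Psi(p)=\int\phi_p\,d\delta_\Gamma-\int\phi_p\,d\delta_{\Gamma'},&\\[3pt]
{\rm(b)}&\Psi(p,\theta)=P_p(\bx)-P_p(\by),&\theta=(\bx,\by)\in\widehat\TT\times\widehat\TT,\\[3pt]
{\rm(c)}&\Psi(p,\theta)=z_{\zeta,\theta}(\phi_p),&\theta\in\Theta_M.
\end{array}
\end{equation}
In case (a), we let $\theta$ range over a single point.

\paragraph{A dimension estimate.} Let $\Theta$ be a compact metric space and $\gamma>0$. Call a continuous function $\Psi$ on $\Lambda\times\Theta$ \emph{$\gamma$-regular} if each $\partial_{t_j}\Psi$ exists and is continuous on $\Lambda\times\Theta$, and
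$$|\Psi(s,t,\theta)-\Psi(\tilde s,t,\tilde\theta)|\le C\big(|s-\tilde s|+d(\theta,\tilde\theta)^\gamma\big).$$
A zero of $\Psi$ is \emph{transverse} if some $\partial_{t_j}\Psi$ is nonzero there.

\begin{lem}\label{Lem:slice}
Suppose that $\Psi$ is $\gamma$-regular and that $\Theta$ has upper box dimension less than $\gamma\eta$. For almost every $t$, the set of $s$ such that $(s,t,\theta)$ is a transverse zero for some $\theta$ has Hausdorff dimension at most $q-1+\eta$.
\end{lem}
\begin{proof}
By taking countable unions, it suffices to treat the zeros with $|\partial_{t_j}\Psi|\ge c$, for fixed $j$ and $c>0$. Let $\delta=2^{-m}$. Cover $[0,1]^q\times\Theta$ by at most $C\delta^{-q-\eta}$ cells, each the product of a cube of side $\delta$ and a set of diameter at most $\delta^{1/\gamma}$. Mark a point $(s_0,\theta_0)$ in each cell. If $m$ is large and the cell contains one of our zeros for the value $t$, then
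\begin{equation}\label{f.bad}
|\Psi(s_0,t,\theta_0)|\le C\delta,\qquad|\partial_{t_j}\Psi(s_0,t,\theta_0)|\ge c/2.
\end{equation}

Fix all coordinates of $t$ except $t_j$. By uniform continuity, $[-1,1]$ splits into a bounded number of intervals on which $\partial_{t_j}\Psi$ oscillates by less than $c/4$. If such an interval contains a solution of \eqref{f.bad}, then $|\partial_{t_j}\Psi|\ge c/4$ throughout it. So \eqref{f.bad} has probability at most $C\delta$.

The number $N_m(t)$ of cells satisfying \eqref{f.bad} thus has expectation at most $C2^{m(q-1+\eta)}$. By the Markov inequality and the Borel--Cantelli lemma, almost surely $N_m(t)\le m^22^{m(q-1+\eta)}$ for all large $m$. The corresponding cubes cover the set in question.
\end{proof}

\paragraph{Regularity of the relations.}
\begin{Claim}
There is one $\gamma>0$ for which all the functions \eqref{f.tests} are $\gamma$-regular.
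\end{Claim}
\begin{proof}[Proof of the Claim]
The maps $T_p$ form a compact subset of $\cE^5$. By Lemma~\ref{Lem:conjugacy}, the functions $h_p-{\rm id}$ and $\phi_p$ are bounded in $C^{0,4a}$ for some $a\in(0,1/4)$. Moreover, $p\mapsto\phi_p\in C^0(\TT)$ has continuous first and second derivatives in each coordinate of $p$.

Fix one coordinate, with derivative $\partial$, and two points $x\ne y$. The function $G=\phi_p(x)-\phi_p(y)$ satisfies $|G|\le Cd(x,y)^{4a}$ and $|\partial^2G|\le C$. Taylor's formula with step $\frac12d(x,y)^{2a}$ gives $|\partial G|\le Cd(x,y)^{2a}$. Thus $\phi_p$ and $\partial\phi_p$ are bounded in $C^{0,2a}$. They depend continuously on $p$ in $C^0$, and hence in $C^{0,a}$. Writing the increments of $\phi_p$ as integrals of $\partial\phi_p$, we see that $p\mapsto\phi_p\in C^{0,a}$ is continuously differentiable in each coordinate. By Lemma~\ref{Lem:functional}, the functions (a) and (c) are $a/2$-regular.

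For (b), use the second expression in \eqref{f.slope}. Its $n$-th term is continuous in $(p,\bx)$ and bounded by $C\lambda^{-n}$, where $\lambda>1$ is a common expansion rate. By Lemma~\ref{Lem:conjugacy}, the derivative of this term in a given coordinate of $p$ is continuous and bounded by $Cn\lambda^{-n}$. So the series can be differentiated term by term. If two pasts are at distance $\delta$, their $n$-th terms differ by at most $\min\{C\lambda^{-n},C^n\delta^a\}$. For a small fixed $\kappa>0$, this is at most $C\lambda^{-n/2}\delta^{a\kappa}$. Hence (b) is $a\kappa$-regular.
\end{proof}

\paragraph{Breaking the relations.} Fix $p$ with $T_p\notin\cU$, and write $T=T_p$, $h=h_p$. By Lemmas~\ref{Lem:open} and \ref{Lem:conjugacy}, one of $\pm\phi_p$ is not locked. Let $K$ be an associated set that is not a single periodic orbit.

Both $T$ and $f_p$ are real analytic. If $f_p$ is cohomologous to a constant, then relation (a) holds. Otherwise $K$ has zero topological entropy, by Theorem~\ref{Thm:GS} and the variational principle, and Proposition~\ref{Pro:relation} applies. The relations are linear in $f$, so the sign plays no role. In all cases we obtain a zero $(p,\theta)$ of one of the functions \eqref{f.tests}.

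\begin{Claim}
This zero is transverse.
\end{Claim}
\begin{proof}[Proof of the Claim]
When $T$ moves in the direction $v$, the derivative of $\log|T'|\circ h_T$ is
$$\dot\phi_v=\frac{v'+T''Y_v}{T'}\circ h.$$
In cases (a) and (c), define $L(v)$ by putting $\dot\phi_v$ in place of $\phi_p$ in \eqref{f.tests}. In case (b), define $L(v)$ by differentiating the two series term by term in the direction $v$. Then $\partial_{t_j}\Psi(p,\theta)=\varepsilon_jL(e_j)$. By Lemmas~\ref{Lem:conjugacy} and \ref{Lem:functional}, $L$ is linear and continuous for the $C^2$ norm. Trigonometric polynomials are dense, so it is enough to find a smooth $v$ with $L(v)\ne0$.

\smallskip
\emph{Case} (a). Take $v=0$ on $h(\Gamma\cup\Gamma')$, with $v'=T'$ on $h(\Gamma)$ and $v'=0$ on $h(\Gamma')$. Then $Y_v$ vanishes on both orbits, and $L(v)=1$.

\smallskip
\emph{Case} (b). Distinct periodic points have distinct images, so we may assume that $x_1$ is not periodic. Put $x_*=h(x_1)$ and
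\begin{equation}\label{f.atom}
m_*=\sum_{n\ge1:\,x_n=x_1}\frac1{(T^n)'(x_*)}-\sum_{n\ge1:\,y_n=x_1}\frac1{(T^n)'(x_*)}.
\end{equation}
The first sum has only the term $n=1$. The second has at most one term, and its index satisfies $n\ge2$. If this term is present, then $E^nx_1=x_0=Ex_1$. So $Tx_*$ is fixed by $T^{n-1}$, and $|(T^n)'(x_*)|>|T'(x_*)|$. Hence $m_*\ne0$.

We have $f_p'=T''/T'$. The derivative of $T''\circ h_T$ in the direction $v$ is $(v''+T'''Y_v)\circ h$, and that of $T'\circ h_T$ is $O(\|v\|_{C^1})$. Consequently
$$L(v)=\sum_{n\ge1}\left(\frac{(v''/T')(hx_n)}{(T^n)'(hx_n)}-\frac{(v''/T')(hy_n)}{(T^n)'(hy_n)}\right)+O(\|v\|_{C^1}).$$
Let $\omega$ be smooth and compactly supported, with $\omega''(0)=1$. For small $r>0$, take $v(x)=r^2\omega((x-x_*)/r)$ near $x_*$, and $v=0$ elsewhere. As $r\to0$, we have $\|v\|_{C^1}\to0$, while $v''$ stays bounded and converges pointwise to the indicator function of $\{x_*\}$. By dominated convergence, $L(v)\to m_*/T'(x_*)\ne0$.

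\smallskip
\emph{Case} (c). Let $z$ and $g$ be given by Proposition~\ref{Pro:relation}. The set $K$ has box dimension zero and $h$ is H\"older, so $h(K)$ has Lebesgue measure zero. Choose smooth functions $\omega_r:\TT\to[0,1]$, each equal to $1$ near $h(K)$, with $\int\omega_r\,dx\to0$ as $r\to0$. Set
$$c_r=\int_\TT T'g\,\omega_r\,dx,\qquad v(x)=\int_0^x(T'g\,\omega_r-c_r)\,dy.$$
Then $v$ is a smooth function on $\TT$. As $r\to0$, both $c_r$ and $\|v\|_\infty$ tend to $0$, and $\|v\|_{C^1}$ stays bounded. So $\|Y_v\|_{1/2}\to0$ by Lemma~\ref{Lem:conjugacy}. Now
$$\dot\phi_v=g\circ h-\big((1-\omega_r)g\big)\circ h+\frac{T''Y_v-c_r}{T'}\circ h.$$
The second term vanishes near $K$, so $z$ annihilates it. The third tends to $0$ in a fixed H\"older norm. Therefore $L(v)=z(\dot\phi_v)\to z(g\circ h)\ne0$.
\end{proof}

\paragraph{The exceptional parameters.} Fix $\eta>0$. We restrict the functions \eqref{f.tests} to the following compact sets of values of $\theta$.
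\begin{itemize}
\item In case (b), for each $X\in\cX_{\gamma\eta/4}$, take the pairs of pasts with all entries in $X$. Two pasts whose $n$-th entries are within $b^{-2n}$ of each other are at distance at most $b^{-n}$. So this set has upper box dimension less than $\gamma\eta$.
\item In case (c), for each $X\in\cX_{\gamma\eta/(6M)}$, take the configurations in $\Theta_M$ whose endpoints project into $X$. This set also has upper box dimension less than $\gamma\eta$.
\end{itemize}
Together with the functions (a), this gives countably many functions to which Lemma~\ref{Lem:slice} applies.

If $T_p\notin\cU$, the transverse zero found above is a zero of one of these restrictions, by Lemma~\ref{Lem:small}. In case (c), that lemma is applied to the union of $K$ with the finite forward orbits of the rational endpoints. Hence
$$\dim_H\{s:T_s+v_t\notin\cU\}\le q-1+\eta$$
for almost every $t$. Letting $\eta\to0$ along a sequence proves Theorem~\ref{Thm:perturb-map}.\qed

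\subsection{Proof of Theorem~\ref{Thm:perturb-function}}

Now $T$ and $h=h_T$ are fixed, $f_p=f_s+v_t$ and $\phi_p=f_p\circ h$. Theorem~\ref{Thm:GS} is no longer available, so we treat positive entropy separately.

\paragraph{Parameters with zero entropy.} Each function in \eqref{f.tests} is now a linear functional of $f_p$, bounded on $C^1(\TT)$ uniformly in $\theta$. The map $s\mapsto f_s\in C^1(\TT)$ is Lipschitz, the functions $f_p$ are bounded in $C^2$, and $T'$ is H\"older. So the estimates in $\theta$ from Section~\ref{Sec:map} still hold, and all the functions \eqref{f.tests} are $\gamma$-regular for a common $\gamma$.

A zero given by Proposition~\ref{Pro:relation} is transverse as soon as the corresponding linear functional is not identically zero. This is clear in case (a), and it is part of the statement in case (c). In case (b), evaluate the functional on $r\omega'((x-x_*)/r)$, with $\omega$ and $x_*$ as before. As $r\to0$, the value tends to the nonzero number $m_*$ in \eqref{f.atom}.

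The last step of Section~\ref{Sec:map} now applies. For almost every $t$, it gives the bound $q-1$ for the set of $s$ such that $f_{s,t}\notin\cV(T)$ and all minimizing measures of $f_{s,t}$ have zero entropy. It remains to prove the same bound for the set of $s$ with a minimizing measure of positive entropy.

\paragraph{Parameters with positive entropy.} We use the theorem of Bressaud and Quas \cite{BQ}. For a H\"older function on a full shift, it says that the least average over periodic orbits of period at most $n$ exceeds the least average over all invariant measures by $o(n^{-N})$, for every $N$. The same holds for $T$, which is a H\"older factor of the full shift on $b$ symbols. The idea of using this theorem to exclude positive entropy is due to Morris \cite{Mo}. A probabilistic version for Lipschitz functions on shifts appears in \cite{HKL}.

Say that a $T$-invariant measure is \emph{$\delta$-minimizing} for $f$ if its $f$-average is within $\delta$ of the minimum. Fix $\kappa>0$.

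\begin{Claim}
Suppose that $f_p$ has a minimizing measure of positive entropy. Then for all large $m$ there are $j\le2^{\kappa m}$ and two $2^{-m}$-minimizing measures whose integrals of $e_j$ differ by at least $2^{-\kappa m}$.
\end{Claim}
\begin{proof}[Proof of the Claim]
Take an ergodic minimizing measure $\mu$ with entropy greater than some $c>0$. The images under $h$ of the arcs of level $l$ have length at least $\|T'\|_\infty^{-l}$. By the Shannon--McMillan--Breiman theorem, when $l$ is large, those of measure greater than $e^{-cl}$ have total measure less than $1/4$. So any $n$ arcs of length at most $\|T'\|_\infty^{-l}$ cover a set of measure at most $1/4+3ne^{-cl}$. Take $l=\lceil c^{-1}\log(12n)\rceil$. We find $\beta>0$ such that, for large $n$, the $n^{-\beta}$-neighborhood of any set of at most $n$ points has measure at most $1/2$.

Let $n=\lfloor2^{\kappa m/(4\beta)}\rfloor$ with $m$ large. By \cite{BQ}, there is a periodic orbit $\Gamma$ of $T$, of period at most $n$, such that $\delta_\Gamma$ is $2^{-m}$-minimizing. The function
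$$g=\max\{0,\,1-n^\beta d(\cdot,\Gamma)\}$$
satisfies $\int g\,d\delta_\Gamma-\int g\,d\mu\ge1/2$. It is $n^\beta$-Lipschitz, so its Fej\'er mean of order $\lceil n^{2\beta}\rceil$ approximates it within $1/8$. This mean is a combination of the $e_j$ with $j\le n^{3\beta}$, with coefficients bounded by $2$. For one such $j$,
$$\Big|\int e_j\,d\delta_\Gamma-\int e_j\,d\mu\Big|\ge\tfrac18n^{-3\beta}\ge2^{-\kappa m}.\qedhere$$
\end{proof}

Cover $[0,1]^q$ by $2^{qm}$ cubes of side $2^{-m}$. Suppose that the conclusion of the Claim holds at $(s,t)$ with the index $j$, and let $s_0$ be the center of a cube containing $s$. Both measures are then $\delta$-minimizing for $f_{s_0,t}$, where $\delta=C2^{-m}$.

Let $F(\xi)$ be the minimal average of $f_{s_0,t}$ when $t_j$ is replaced by $\xi\in\RR$. This function is concave and $\varepsilon_j$-Lipschitz. Put $\ell=4\delta2^{\kappa m}/\varepsilon_j$. Bound $F(t_j+\ell)$ from above using the measure with the smaller integral of $e_j$, and $F(t_j-\ell)$ using the other one. This gives
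\begin{equation}\label{f.concave}
2F(t_j)-F(t_j+\ell)-F(t_j-\ell)\ge\ell\varepsilon_j2^{-\kappa m}-2\delta=2\delta.
\end{equation}
As a function of $t_j\in\RR$, the left side is nonnegative. Its integral is $\ell^2$ times the total mass of the measure $-F''$, and so is at most $2\varepsilon_j\ell^2$. For $j\le2^{\kappa m}$, the probability of \eqref{f.concave} is therefore at most
$$\varepsilon_j\ell^2/\delta\le C2^{-m+(R+2)\kappa m}.$$

The expected number of cubes for which \eqref{f.concave} holds with some $j\le2^{\kappa m}$ is thus at most $C2^{m(q-1+(R+3)\kappa)}$. By the Claim, a parameter $s$ with a minimizing measure of positive entropy lies in such a cube for all large $m$. As in Lemma~\ref{Lem:slice}, for almost every $t$ these parameters have Hausdorff dimension at most $q-1+(R+3)\kappa$. Letting $\kappa\to0$ along a sequence finishes the proof.\qed

\end{document}
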